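\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{\sc Proposition}
\newtheorem{lemma}{\sc Lemma}
\theoremstyle{definition}
\newtheorem{defi}{\sc Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Uniqueness of SRB measures]{On the uniqueness of SRB measures near the time-one map of a geodesic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the statistical behaviour of dissipative perturbations of time-one maps of Anosov flows.

We prove that every diffeomorphism $C^2$ close to the time-one map of the geodesic flow on a closed negatively curved surface has a unique SRB measure. Its basin has full volume, and it depends continuously on the diffeomorphism. The perturbation is arbitrary, and its center exponent may be positive, negative or zero.

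The same holds for every mixing volume preserving Anosov flow in dimension three, for geodesic flows on hyperbolic manifolds of any dimension, and for non-integrable circle extensions of area preserving Anosov diffeomorphisms.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The time-one map of the geodesic flow on a closed negatively curved surface is the classical example of a partially hyperbolic diffeomorphism that is not Anosov. Its conservative perturbations are ergodic \cite{GPS,Wi}. A general perturbation does not preserve volume, and the first question about it is whether typical orbits still share the same statistics.

\begin{defi}
Let $f$ be a diffeomorphism of a closed manifold $M$. The \emph{basin} of an invariant probability measure $\mu$ is the set of $p\in M$ such that $\frac1n\sum_{j<n}\delta_{f^j(p)}$ converges weakly to $\mu$. We call $\mu$ an \emph{SRB measure} (or physical measure) if its basin has positive volume.
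\end{defi}

The general theory requires a sign for the center Lyapunov exponent. There are finitely many SRB measures when the center is mostly contracting \cite{BV,Do1} or mostly expanding \cite{ABV,AV1}. Uniqueness is then deduced from some form of transitivity, as in \cite{BDPP,AV2}. The time-one map of a flow is an isometry on the center, so it belongs to neither class.

Dolgopyat \cite{Do2} proved that u-Gibbs states are differentiable at the time-one map of a geodesic flow. He also showed that along a generic one-parameter deformation, small non-zero parameters have a unique SRB measure, with non-zero center exponent. This does not describe a neighbourhood. Other results on almost neutral centers assume that an invariant foliation is absolutely continuous \cite{VY} or Lipschitz \cite{Bor}, which a general perturbation does not satisfy.

Two results cover a full neighbourhood of a map with isometric center. Zhang \cite{Zh} proved existence, uniqueness and smooth dependence of the SRB measure near every stably ergodic endomorphism $(x,y)\mapsto(\ell x,y+\varphi(x))$ of $\T^2$. His proof uses transversality of unstable cones, which is a feature of non-invertible maps. For diffeomorphisms, Tsujii and Zhang \cite{TZ} recently obtained a unique SRB measure, and exponential convergence to it, on a $C^s$ neighbourhood of the time-one map of a \emph{generic} volume preserving Anosov flow in dimension three, with $s$ large. Their genericity condition expresses the roughness of $E^s\oplus E^u$ at all small scales. It does not cover geodesic flows, for which this bundle is a smooth contact structure.

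The purpose of this paper is to settle existence and uniqueness for the geodesic flow. We do so in the $C^2$ topology, with no genericity assumption on the flow or on the perturbation. We do not use a spectral gap. The key point is an argument which applies when the center exponent vanishes although the center is not isometric.

\section{Main results}

\begin{thm}\label{thm1}
Let $f_0$ be the time-one map of a smooth, topologically mixing, volume preserving Anosov flow on a closed three-manifold, for instance the geodesic flow of a closed surface of negative curvature. Then every diffeomorphism $f$ in a $C^2$ neighbourhood of $f_0$ has a unique SRB measure $\mu_f$. Its basin has full volume, and $f\mapsto\mu_f$ is continuous.
\end{thm}

The mixing hypothesis is necessary. A non-mixing flow is a suspension with constant roof. After an arbitrarily small change of speed, its time-one map has a continuum of periodic surfaces and no SRB measure.

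Theorem \ref{thm1} is a case of a statement in any dimension. Let $M$ be closed and connected, and let $\phi^t$ be a smooth flow on $M$. We call a smooth diffeomorphism $f_0$ a \emph{model map} in either of the following cases.
\begin{itemize}
\item[(F)] $\phi^t$ is a transitive Anosov flow and $f_0=\phi^1$.
\item[(E)] $\phi^t$ is a free action of $\T=\R/\Z$, and $f_0$ commutes with it and induces a transitive Anosov diffeomorphism of $M/\T$.
\end{itemize}
A model map is partially hyperbolic, with splitting $E^s\oplus E^c\oplus E^u$ and with $E^c$ tangent to the flow. So is every nearby map, with $\dim E^c=1$.

\begin{defi}
A model map is \emph{bunched} if
\[
\sup_{p\in M,\ n\ge0}\|Df_0^n|E^s(p)\|\,\|Df_0^n|E^u(p)\|<\infty .
\]
A \emph{quadrilateral} is a path made of four short legs, alternately unstable and stable, from a point $p$ to a nearby point $\phi^\Delta(p)$. It is \emph{open} if $\Delta\neq0$. The map $f_0$ is \emph{non-integrable} if there are arbitrarily small open quadrilaterals. It is \emph{nowhere integrable} if there is one in every non-empty open set.
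\end{defi}

\begin{defi}
A \emph{u-Gibbs state} of $f$ is an invariant probability measure whose conditional measures on strong unstable leaves are absolutely continuous. The \emph{center exponent} of an invariant measure $\mu$ is $\int\log\|Df|E^c\|\,d\mu$.
\end{defi}

\begin{thm}\label{thm2}
Let $f_0$ be a bunched model map. Assume that $f_0$ is nowhere integrable, or that $\dim M=3$ and $f_0$ is non-integrable. Then $f_0$ has a $C^2$ neighbourhood $\cU$ with the following properties.
\begin{enumerate}
\item Every $f\in\cU$ has a unique SRB measure $\mu_f$. It is ergodic and its basin has full volume.
\item If some u-Gibbs state of $f\in\cU$ has non-positive center exponent, then $\mu_f$ is the only u-Gibbs state of $f$.
\item The map $f\mapsto\mu_f$ is continuous on $\cU$.
\end{enumerate}
\end{thm}

A volume preserving model map in dimension three is bunched, and a mixing Anosov flow in dimension three is non-integrable \cite{Pl}. So Theorem \ref{thm2} implies Theorem \ref{thm1}. Contact Anosov flows are nowhere integrable \cite{KB}, so Theorem \ref{thm2} applies to the geodesic flow of a closed manifold of constant negative curvature in any dimension. It also applies to non-integrable circle extensions of area preserving Anosov diffeomorphisms of $\T^2$, including the partially hyperbolic automorphisms of Heisenberg nilmanifolds. These are the invertible counterparts of the maps in \cite{Zh}.

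The proof attaches to $f$ the time $N$ up to which the center derivative stays polynomially bounded. Up to this time, unstable discs equidistribute at a polynomial rate of arbitrarily large order. If $N=\infty$ this finishes the proof. If $N<\infty$, the failure of the bound at time $N+1$ forces the center derivative to drift or fluctuate by a fixed power of $1/N$. This is far larger than the precision of equidistribution, and it allows us to synchronise orbits when the exponent is non-positive.

Several ideas are borrowed. A dichotomy between isometric and hyperbolic behaviour near isometries is due to Dolgopyat and Krikorian \cite{DK}, for random maps. We use a weak Poincar\'e inequality in the sense of \cite{RW}, coupling of unstable discs as in \cite{Do1}, and powers of the distance as Lyapunov functions near the diagonal as in \cite{BS}.

\subsection*{Further aspects}

1. We obtain no rate of mixing for $f$, and we do not prove that $f\mapsto\mu_f$ is differentiable away from $f_0$. For the flows it covers, \cite{TZ} gives stronger statistical conclusions than ours. We do not know whether linear response holds on a whole neighbourhood of the time-one map of a geodesic flow.

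2. Bunching is used only to verify condition (H3) below. We do not know whether Theorem \ref{thm2} holds without it.

\subsection*{Plan of the paper}
In Section \ref{sec3} we reduce Theorem \ref{thm2} to a statement about Markov chains, Proposition \ref{dich}. Section \ref{sec4} treats times up to $N$. Section \ref{sec5} treats the case $N<\infty$ and completes the proof of Proposition \ref{dich}. The chain associated with $f$ is constructed in the Appendix.

\section{Non-integrable chains}\label{sec3}

Fix a topologically mixing subshift of finite type. Let $\Sigma^-$ be its space of \emph{pasts} $\omega=(\dots,\omega_{-1},\omega_0)$. A \emph{future} is a sequence $x=(x_1,x_2,\dots)$. All words and concatenations are understood to be admissible. The cylinder $[w]$ is the set of pasts ending with the word $w$.

Fix $\alpha,\beta,c_0\in(0,1)$. Put $d(\omega,\omega')=\beta^k$, where $k$ is the length of the longest common ending. On $Y=\Sigma^-\times\T$ we use the distance $d(\omega,\omega')+|t-t'|$, also written $d$. We denote by $\|\cdot\|$ the $\alpha$-H\"older norm on $Y$. Fix also $\alpha$-H\"older functions $q_a(\omega)\ge c_0$, indexed by the symbols $a$ that may follow $\omega$, with $\sum_aq_a=1$.

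A \emph{chain} consists of orientation preserving $C^1$ diffeomorphisms $g_\omega$ of $\T$ and of probabilities $p_a(y)\geq c_0$, $y\in Y$. From $y=(\omega,t)$ it moves to
\[
T_ay=(\omega a,\,g_{\omega a}(t))
\]
with probability $p_a(y)$. For a word $w$ we write $T_wy=(\omega w,g_{\omega,w}(t))$ for the composed move and $p_w(y)$ for its probability. We denote by $X_k$ the state at time $k$ and by $\PP_y$ the law of the future when $X_0=y$. Put
\[
\psi(\omega,t)=\log g_\omega'(g_\omega^{-1}t),\qquad S_w(y)=\log g_{\omega,w}'(t),\qquad S_k=\sum_{j=1}^k\psi(X_j).
\]
Thus $S_k=S_w(X_0)$ when the first $k$ symbols form the word $w$.

\begin{defi}\label{defchain}
Let $\kappa>0$. By \emph{data} we mean a constant $C_0$, two cylinders $B,B'$ with the same last symbol, and an interval $J\subset\T$ of positive length. A chain is \emph{$(\kappa,\eps)$-admissible} for these data if the following hold.
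\begin{itemize}
\item[(H1)] $|g_\omega(t)-g_{\omega'}(t)|\le C_0\,d(\omega,\omega')$, $\|\psi\|\le C_0$ and $\|\log p_a\|\le C_0$.
\item[(H2)] $|\psi|\le\eps$ and $|\log p_a(\omega,t)-\log q_a(\omega)|\le\eps$.
\item[(H3)] For all $\omega\in B$, $\omega'\in B'$, $t\in\T$, $t'\in t+J$ and $0<\eta<1$,
\[
\PP_{(\omega,t)}\{x:\ |H^x_{\omega,\omega'}(t)-t'|\le\eta\}\ \ge\ C_0^{-1}\eta^{1+\kappa}.
\]
\end{itemize}
\end{defi}

Here $H^x_{\omega,\omega'}$ is the \emph{stable holonomy}, defined as follows. For $\omega,\omega'$ with the same last symbol let $H_w=g_{\omega',w}^{-1}\circ g_{\omega,w}$. We always assume $\beta e^{\eps}\le\beta^{1/2}$. By (H1) and (H2), appending a symbol to $w$ changes $H_w$ by at most $C(\beta e^\eps)^{|w|}d(\omega,\omega')$. So $H_w$ converges to a limit $H^x_{\omega,\omega'}$ along the initial words $w$ of $x$, and
\begin{equation}\label{hol}
|H_w(t)-H^x_{\omega,\omega'}(t)|\le C\beta^{|w|/2}\,d(\omega,\omega').
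\end{equation}
This includes the empty word, for which $H_w$ is the identity.

The proof of Theorem \ref{thm2} rests on two propositions.

\begin{prop}\label{dich}
There is $\kappa>0$, depending only on $\alpha,\beta,c_0$, such that for any data and all sufficiently small $\eps$, every $(\kappa,\eps)$-admissible chain satisfies at least one of the following.
\begin{itemize}
\item[(I)] It has a unique stationary measure.
\item[(II)] Every stationary measure $\mu$ has $\int\psi\,d\mu>0$. Moreover, given pasts $\omega_i$ and open intervals $I_i$, $i=1,2$, there are words $w_i$ and points $t_i\in I_i$ such that the states $(\omega_i',t_i')=T_{w_i}(\omega_i,t_i)$ have the same last symbol and satisfy $H^x_{\omega_1',\omega_2'}(t_1')=t_2'$ for some $x$.
\end{itemize}
\end{prop}

\begin{prop}\label{coding}
Let $f_0$ be as in Theorem \ref{thm2}. There are a subshift and $\alpha,\beta,c_0,(q_a)$ such that for every $\kappa>0$ there are data with the following property. For every $\eps>0$, each $f$ sufficiently $C^2$ close to $f_0$ has a $(\kappa,\eps)$-admissible chain and a continuous surjection $(\omega,x,s)\mapsto z(\omega,x,s)\in M$, $s\in\R$, such that:
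\begin{itemize}
\item[(a)] The \emph{plaque} $W(\omega,s)=\{z(\omega,x,s)\}_x$ lies in a strong unstable leaf. It carries a probability measure, equivalent to leaf volume, under which $x$ is almost surely well defined and has law $\PP_{(\omega,s)}$.
\item[(b)] The curves $s\mapsto z(\omega,x,s)$ are $C^1$ and tangent to $E^c$, with speed bounded above and below on $[0,1]$.
\item[(c)] There are lifts $\tilde g_\omega$ of $g_\omega$ to $\R$, continuous in $\omega$, with the following property. In case {\rm(E)}, $z$ is $1$-periodic in $s$ and $f(z(\omega,ax,s))=z(\omega a,x,\tilde g_{\omega a}(s))$. In case {\rm(F)},
\[
z(\omega,x,s+1)=f(z(\omega,x,s)),\qquad z(\omega,ax,s)=z(\omega a,x,\tilde g_{\omega a}(s)),
\]
and $\tilde g_{\omega,w}(s)\le s-c|w|+C$ for some constants $c,C>0$.
\item[(d)] If $\omega,\omega'$ have the same last symbol, then $z(\omega',x,s')$ lies in the strong stable leaf of $z(\omega,x,s)$ for some lift $s'$ of $H^x_{\omega,\omega'}(s)$.
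\end{itemize}
\end{prop}

We also use the following published results. They concern $C^2$ partially hyperbolic diffeomorphisms with one-dimensional center.
\begin{itemize}
\item[(G1)] u-Gibbs states exist, and their ergodic components are u-Gibbs states. For an ergodic one there is a strong unstable leaf almost every point of which is in the basin. Limits of u-Gibbs states of $f_j\to f$ are u-Gibbs states of $f$. For almost every point of $M$, all limits of the empirical measures are u-Gibbs states. See \cite[Section 11.2]{BDV} and \cite{CYZ}.
\item[(G2)] If every u-Gibbs state has positive center exponent, then there are finitely many SRB measures and their basins cover almost all of $M$. They are ergodic, with absolutely continuous conditional measures on discs tangent to $E^c\oplus E^u$ \cite{ABV,AV1}. By absolute continuity of the strong stable foliation, each basin therefore contains almost all of some non-empty open set.
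\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm2}]
Choose $\kappa$, then the data, then $\eps$ and $\cU$, so that both propositions apply to every $f\in\cU$.

Let $p=z(\omega,x,s)$ with $s\in[0,1)$, and let $s_k=\tilde g_{\omega,x_1\cdots x_k}(s)$. Put $n_k=k$ in case (E) and $n_k=-\lfloor s_k\rfloor$ in case (F). The sequence $n_k$ has bounded increments and grows linearly. By (b) and (c),
\begin{equation}\label{expo}
S_k=\log\|Df^{n_k}|E^c(p)\|+O(1).
\end{equation}
For a continuous function $\Phi$ on $M$ there is a continuous function $\tilde\Phi$ of a state and a future such that
\begin{equation}\label{birk}
\sum_{i<k}\tilde\Phi(X_i;x_{i+1},x_{i+2},\dots)=\sum_{0\le j<n_k}\Phi(f^jp)+O(1).
\end{equation}
In case (E) take $\tilde\Phi=\Phi\circ z$. In case (F) let $\chi$ be continuous, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and take
\[
\tilde\Phi(\omega,s;x)=\sum_{j\in\Z}\big(\chi(s+j)-\chi(\tilde g_{\omega x_1}(s)+j)\big)\,\Phi(f^jz(\omega,x,s)).
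\]
This is $1$-periodic in $s$, and the left side of \eqref{birk} telescopes. Recall also that, from any initial state, almost surely every limit of the empirical measures of $(X_k)$ is stationary \cite{Br}.

Assume (I). The function $\tilde\Phi$ is a uniform limit of functions which depend on the state and on finitely many, say $m$, future symbols. Such a function is a continuous function of $X_{i+m}$. So the averages of $\tilde\Phi$ converge almost surely, to a limit that does not depend on the initial state. Apply \eqref{birk} to $\Phi$ and to the constant $1$. It follows that the Birkhoff averages of $\Phi$ converge to one and the same number at almost every point of every plaque. Every strong unstable leaf contains an iterate of a plaque. By (G1), $f$ has a unique u-Gibbs state, which is ergodic and has a basin of full volume.

Assume (II). Then $\liminf S_k/k>0$ almost surely from every state. By \eqref{expo} and (G1), every u-Gibbs state has positive center exponent, so (G2) applies. Let $O_1,O_2$ be open sets almost contained in the basins of two SRB measures. Each $O_i$ has an iterate which contains a set $\bigcup_{s\in I_i}W(\omega_i,s)$, with $I_i$ an open interval. By (II), (c) and (d), some strong stable leaf meets an iterate of $O_1$ and an iterate of $O_2$. Basins are invariant and saturated by strong stable leaves, and the strong stable foliation is absolutely continuous. So the two basins intersect and the two measures coincide. This proves (1) and (2).

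For (3), let $f_j\to f$ in $\cU$ and $\mu_{f_j}\to\mu$. By (G1), $\mu$ is a u-Gibbs state of $f$, and we are done if there is only one. Otherwise, by (2) and (G1), all u-Gibbs states of $f$, and of $f_j$ for large $j$, have positive center exponent. By (G2), the entropy of $\mu_{f_j}$ is $\int\log|\det Df_j|_{E^c\oplus E^u}|\,d\mu_{f_j}$. Since the center is one-dimensional, entropy is upper semicontinuous jointly in the map and the measure \cite{LVY}. With Ruelle's inequality, this gives Pesin's formula for almost every ergodic component of $\mu$. These components are hyperbolic, so they are SRB measures by \cite{LY}. Hence $\mu=\mu_f$.
\end{proof}

\section{Mixing up to the isometric time}\label{sec4}

In this section and the next we fix an admissible chain, with Markov operator $\cP\varphi(y)=\sum_ap_a(y)\varphi(T_ay)$. The letter $K$ denotes positive constants that depend only on $\alpha,\beta,c_0$. The letters $C,c$ denote positive constants that may also depend on the subshift, on $(q_a)$ and on the data, but not on $\eps$ or the chain.

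Parameters are chosen in the following order. First comes an exponent $A$, large in terms of the constants $K$, which do not depend on it. Then come $A_1,A_2$ and $\kappa$, depending only on $A,\alpha,\beta,c_0$. Then, given the data, we choose a large integer $n_0$. Finally $\eps$ is taken small.

\begin{defi}
The \emph{isometric time} of the chain is the largest $N\le\infty$ such that $|S_w(y)|\le\log(2|w|)$ for all $y$ and all words with $1\le|w|\le N$.
\end{defi}

By (H2), $N\to\infty$ as $\eps\to0$.

\subsection{Distortion and densities}

\begin{lemma}\label{dist}
Let $|w|\le n\le N$, and let $y,y'$ have the same last symbol. Then $d(T_wy,T_wy')\le Cn\,d(y,y')$ and
\[
|S_w(y)-S_w(y')|+|\log p_w(y)-\log p_w(y')|\le Cn^2d(y,y')^\alpha .
\]
Moreover $\|\cP^k\varphi\|\le Cn^2\|\varphi\|$ for all $k\le n$.
\end{lemma}

\begin{proof}
Every composition of at most $n$ of the maps $g$ has derivative at most $2n$. Replacing $\omega$ by $\omega'$ changes the $j$-th map by at most $C_0\beta^jd(\omega,\omega')$. Summing over $j$ gives the first bound. The second follows by summing (H1) along the two orbits. It implies $\sum_{|w|=k}|p_w(y)-p_w(y')|\le Cn^2d(y,y')^\alpha$, and this gives the last bound.
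\end{proof}

Let $\nu$ be a stationary measure of the chain on $\Sigma^-$ with probabilities $q_a$. We have $\nu[w]\ge c\,c_0^{|w|}$. The products $q_w(\omega)$ and $q_w(\omega')$ agree up to a factor $C$ when $\omega,\omega'$ have the same last symbol.

Let $\pi_0=\nu\times dt$, and let $\pi_k$ be the law of $X_k$ when $X_0$ has law $\pi_0$. Then $\pi_k=\rho_k\pi_0$, where $\rho_0=1$ and
\begin{equation}\label{rec}
\rho_{k+1}(T_ay)=\rho_k(y)\,\frac{p_a(y)}{q_a(\omega)}\,e^{-\psi(T_ay)},\qquad y=(\omega,t).
\end{equation}
By (H2), each step multiplies the density by a factor in $[e^{-2\eps},e^{2\eps}]$. Inverses of compositions of at most $n\le N$ maps also have derivative at most $2n$. So \eqref{rec} and (H1) give
\begin{equation}\label{loghol}
|\log\rho_k(\omega,t)-\log\rho_k(\omega,t')|\le Cn^2|t-t'|^\alpha,\qquad k\le n\le N .
\end{equation}
Let $\rho_k^w(t)$ be the average of $\rho_k(\cdot,t)$ over $[w]$ with respect to $\nu$. It also satisfies \eqref{loghol}. Put $\gamma=1/20$.

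\begin{prop}\label{mix}
For every integer $n$ with $n_0\le n\le N$ we have
\begin{itemize}
\item[$(a_n)$] $|\log\rho_k^w(t)|\le\gamma\log n+2\eps|w|$ for all $k\le n$, all words $w$ and all $t$;
\item[$(b_n)$] $\osc\cP^n\varphi\le n^{-A}\|\varphi\|$ for all $\varphi$.
\end{itemize}
\end{prop}

For $n_0\le n\le n_0^2$, statement $(a_n)$ follows from \eqref{rec} when $\eps$ is small. So the proposition follows by induction from Lemmas \ref{ab} and \ref{ba} below.

\subsection{A weak Poincar\'e inequality}

\begin{lemma}\label{ab}
If $n_0\le n\le N$, then $(a_n)$ implies $(b_n)$.
\end{lemma}

\begin{proof}
Let $\eta=n^{-A_1}$ and $m=\lceil A_2\log n\rceil$. The exponent $A_1$ is fixed at the end of the proof. We choose $A_2$ so that $\beta^{m/2}\le\eta/n$, and we take $\kappa=\gamma/A_1$ and $\eps\le\gamma/(4A_2)$. Then
\[
\eta^{-\kappa}=n^\gamma,\qquad e^{2\eps m}\le n^\gamma .
\]
Let $\Phi\ge0$ and $k\le n$. Replace $\Phi(\cdot,t)$ by its minimum on each cylinder of length $m$ and apply $(a_n)$. This gives
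\begin{equation}\label{comp}
\pi_0(\Phi)\le n^{2\gamma}\pi_k(\Phi)+\eta^\alpha\|\Phi\|,\qquad
\pi_k(\Phi)\le n^{2\gamma}\pi_0(\Phi)+\eta^\alpha\|\Phi\| .
\end{equation}

Let $\|\varphi\|\le1$ and $u_k=\cP^{n-k}\varphi$ for $0\le k\le n$. Then $|u_k|\le1$ and $\|u_k\|\le Cn^2$. Let $V_k$ be the variance of $u_k$ under $\pi_k$. For $k\le l$ put
\[
e_{k,l}(y)=\sum_{|w|=l-k}p_w(y)\,|u_l(T_wy)-u_k(y)|^2=\cP^{l-k}(u_l^2)(y)-u_k(y)^2 .
\]
The mean $\pi_k(u_k)$ does not depend on $k$, so $\pi_k(e_{k,l})=V_l-V_k$. In particular $V_k$ is non-decreasing. Also $\|e_{k,l}\|\le Cn^4$.

Fix $m_1$ such that every past can be brought into $B$ by a word of length $m_1$ which depends only on its last symbol. Let $j=k+m_1$ and $l=j+m\le n$. Put $v=u_j$ and
\[
\cE=V_l-V_k+n^4\eta^\alpha .
\]
By \eqref{comp},
\begin{equation}\label{energy}
\pi_0(e_{k,j})+\pi_0(e_{j,l})\le Cn^{2\gamma}\cE .
\end{equation}
We will bound $V_k$ in terms of $\cE$.

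\emph{Step 1: $v$ is almost invariant under stable holonomy.} Let $\omega\in B$, $\omega'\in B'$ and $|w|=m$. The states $T_w(\omega,t)$ and $T_w(\omega',H_wt)$ have the same circle coordinate and the same last $m$ symbols. So the values of $u_l$ at these states differ by at most $Cn^2\eta^\alpha$. By (H2) we have $|\log H_w'|\le2\eps m$, and $p_w(\omega,t)\le Ce^{2\eps m}p_w(\omega',t')$ for all $t,t'$. Compare each of $v(\omega,t)$ and $v(\omega',H_wt)$ with the corresponding value of $u_l$, and substitute $t'=H_wt$ in the second term. We obtain
\begin{multline}\label{step1}
\int\sum_{|w|=m}p_w(\omega,t)\,|v(\omega,t)-v(\omega',H_wt)|^2dt\\
\le Cn^{2\gamma}\int\big(e_{j,l}(\omega,t)+e_{j,l}(\omega',t)\big)dt+Cn^4\eta^{2\alpha}.
\end{multline}

\emph{Step 2: $v$ is almost constant over $B$.} By \eqref{hol} and (H3), for $t'\in t+J$ the words with $|H_wt-t'|\le2\eta$ have total probability at least $c\,\eta^{1+\kappa}$. For a given $w$, the set of such $t'$ has length at most $4\eta$, and $v(\omega',\cdot)$ varies by at most $Cn^2\eta^\alpha$ on it. Therefore
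\begin{multline*}
\int_{t+J}|v(\omega,t)-v(\omega',t')|^2dt'\\
\le C\eta^{-\kappa}\Big(\sum_{|w|=m}p_w(\omega,t)|v(\omega,t)-v(\omega',H_wt)|^2+n^4\eta^{2\alpha}\Big).
\end{multline*}
Integrate over $t$ and over $(\omega,\omega')\in B\times B'$. By \eqref{step1} and \eqref{energy},
\[
\iint_{B\times B'}\int_J\|v(\omega,\cdot)-v(\omega',\cdot+s)\|_{L^2}^2\,ds\,d\nu\,d\nu\le Cn^{5\gamma}\cE .
\]
The non-trivial Fourier coefficients of the uniform probability measure on $J$ have modulus at most $1-c$. By Parseval's identity, any $F_1,F_2\in L^2(\T)$ satisfy
\[
\int_J\|F_1-F_2(\cdot+s)\|_{L^2}^2\,ds\ge c\,\Big\|F_1-\int F_2\Big\|_{L^2}^2 .
\]
Choosing a suitable $\omega'$, we find a constant $b\in[-1,1]$ with
\begin{equation}\label{step2}
\int_{B\times\T}|v-b|^2d\pi_0\le Cn^{5\gamma}\cE .
\end{equation}

\emph{Step 3: decay of the variance.} Let $w(y)$ be the word of length $m_1$ that brings $y$ into $B\times\T$. Since $p_{w(y)}(y)\ge c_0^{m_1}$, we have $|u_k(y)-v(T_{w(y)}y)|^2\le Ce_{k,j}(y)$. For the same reason, the image of $\pi_0$ under $y\mapsto T_{w(y)}y$ is at most $C\pi_{m_1}\le C\pi_0$. So \eqref{energy} and \eqref{step2} give $\pi_0(|u_k-b|^2)\le Cn^{5\gamma}\cE$. By \eqref{comp},
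\[
V_k\le\pi_k(|u_k-b|^2)\le Cn^{7\gamma}\cE\le n^{1/2}\big(V_l-V_k+n^4\eta^\alpha\big).
\]
Equivalently,
\[
V_k-n^{9/2}\eta^\alpha\le(1+n^{-1/2})^{-1}\big(V_l-n^{9/2}\eta^\alpha\big).
\]
We iterate this $\lfloor n/(m+m_1)\rfloor$ times from $k=0$. As $V_l\le1$, we get $V_0\le e^{-n^{1/3}}+n^{9/2}\eta^\alpha\le n^5\eta^\alpha$.

Suppose that $|u_0-\pi_0(u_0)|>n^{-A}/2$ at some point. Then this quantity exceeds $n^{-A}/4$ on a ball of radius $n^{-(A+3)/\alpha}$. A ball of radius $r\le1$ has $\pi_0$-measure at least $cr^K$. Hence $V_0\ge c\,n^{-2A-K(A+3)/\alpha}$. This is a contradiction if $A_1$ is large in terms of $A,\alpha$ and $K$.
\end{proof}

\subsection{Control of the densities}

\begin{lemma}\label{ba}
Let $n_0^2<n\le N$ and $n'=\lceil\sqrt n\,\rceil$. Then $(a_{n'})$ and $(b_{n'})$ imply $(a_n)$.
\end{lemma}

\begin{proof}
Let $\ell=n^{-3/\alpha}$, and let $m_0\le K\log n$ be the least integer with $\beta^{m_0}\le\ell$. By \eqref{loghol}, $\log\rho_k(\omega,\cdot)$ varies by $O(1/n)$ on intervals of length $C\ell$, for all $k\le n$.

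Suppose first that $|w|\le m_0$. We claim that
\begin{equation}\label{shallow}
|\log\rho^w_k(t)|\le\gamma\log n'+2\eps|w|+1,\qquad k\le n .
\end{equation}
For $k\le n'$ this follows from $(a_{n'})$. Let $k>n'$. Let $\varphi$ be the product of the indicator function of $[w]$ and a tent function of height $1$ and width $\ell$ centred at $t$. Then $\|\varphi\|\le n^K$, and $\pi_{n'}(\varphi)\ge n^{-K}$ by $(a_{n'})$. By $(b_{n'})$,
\[
|\pi_k(\varphi)-\pi_{n'}(\varphi)|=|(\pi_{k-n'}-\pi_0)(\cP^{n'}\varphi)|\le n^{K-A/2}.
\]
Since $A$ is large, the ratio $\pi_k(\varphi)/\pi_{n'}(\varphi)$ is close to $1$. Hence so is $\rho^w_k(t)/\rho^w_{n'}(t)$, and \eqref{shallow} follows.

Now let $w=w'w''$ with $|w'|=m_0$ and $|w''|=j\ge1$. If $k\le j$, then $|\log\rho_k|\le2\eps|w|$ by \eqref{rec}. Let $k>j$ and $\omega\in[w']$. By \eqref{rec},
\[
|\log\rho_k(\omega w'',t)-\log\rho_{k-j}(\omega,t_\omega)|\le2\eps j,\qquad t_\omega=g_{\omega,w''}^{-1}(t).
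\]
As $\omega$ ranges over $[w']$, the point $t_\omega$ moves by at most $C\sum_ie^{\eps i}\beta^{m_0+i}\le C\ell$. The restriction of $\nu$ to $[w]$ is the image of $q_{w''}\,\nu|_{[w']}$, and $q_{w''}$ is constant on $[w']$ up to a factor $C$. So for any fixed $\omega\in[w']$,
\[
|\log\rho_k^w(t)-\log\rho_{k-j}^{w'}(t_\omega)|\le2\eps j+C .
\]
With \eqref{shallow}, we conclude in all cases that $|\log\rho^w_k|\le\gamma\log n'+2\eps|w|+C$. This implies $(a_n)$ when $n_0$ is large.
\end{proof}

If $N=\infty$, then $(b_n)$ holds for all large $n$. The stationary measure is then unique, and alternative (I) holds.

\section{Beyond the isometric time}\label{sec5}

From now on $N<\infty$. By taking $\eps$ small we may assume that $N$ exceeds any given constant $C$. We run the chain in \emph{blocks} of $N$ steps. Put $\sigma=\alpha/2$.

\subsection{Fluctuations of the derivative}

Define
\[
U=\sum_{n=1}^{N-1}\big(\cP^n\psi-\pi_n(\psi)\big),\qquad\lambda=\pi_N(\psi).
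\]
By Proposition \ref{mix} and Lemma \ref{dist},
\begin{equation}\label{Ubounds}
|U|\le C,\qquad\|U\|\le CN^3,\qquad|\cP^N\psi-\lambda|\le CN^{-A}.
\end{equation}
In particular $|\int\psi\,d\mu-\lambda|\le CN^{-A}$ for every stationary measure $\mu$.

Let $\xi_k=\psi(X_k)+U(X_k)-U(X_{k-1})$. Since $\cP\psi+\cP U-U=\cP^N\psi$, the conditional expectation of $\xi_k$ given the past is $\lambda+O(N^{-A})$. The sum over one block is
\[
\Xi=\sum_{k=1}^N\xi_k=S_N+U(X_N)-U(X_0).
\]
For every initial state $y$ it satisfies
\begin{equation}\label{Xi}
|\Xi|\le\log(2N)+C,\qquad|\EE_y\Xi-N\lambda|\le CN^{1-A}.
\end{equation}

\begin{lemma}\label{fluct}
There is $\delta=N^{-K}$ such that, if $N\lambda\ge-\delta$, then $\EE_ye^{\sigma\Xi}\ge1+\delta$ for all $y\in Y$.
\end{lemma}

\begin{proof}
By the definition of $N$, there is an orbit with $|S_{N+1}|>\log(2N+2)$. As $U$ is bounded, $|\xi_k|\ge1/N$ at some step of this orbit. So the function $G(y)=\EE_y\xi_1^2$ has maximum at least $c_0N^{-2}$.

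Since $\|G\|\le CN^3$, we have $G\ge c_0N^{-2}/2$ on a set $[w]\times I$ with $|w|\le K\log N$ and $|I|\ge N^{-K}$. By $(a_N)$ we get $\pi_{N-1}(G)\ge N^{-K}$. By $(b_{N-1})$ we have $\osc\cP^{N-1}G\le CN^{3-A}$. Since $A$ is large, it follows that
\[
\EE_y\xi_N^2=\cP^{N-1}G(y)\ge N^{-K}\quad\text{for all }y .
\]
Write $\xi_k=\lambda+\zeta_k+O(N^{-A})$, where the $\zeta_k$ are martingale differences. By orthogonality,
\[
\EE_y\Big(N\lambda+\sum_{k\le N}\zeta_k\Big)^2\ge\EE_y(\lambda+\zeta_N)^2 .
\]
Hence $\EE_y\Xi^2\ge N^{-K_1}$ for all $y$, with $K_1$ depending only on $\alpha,\beta,c_0$.

Put $\delta=N^{-K_1-1}$. We use $e^x\ge1+x+\frac12x^2e^{-|x|}$, and $e^{-\sigma|\Xi|}\ge cN^{-1/2}$ by \eqref{Xi}. If $N\lambda\ge-\delta$, then
\[
\EE_ye^{\sigma\Xi}\ge1-\delta-CN^{1-A}+cN^{1/2}\delta\ge1+\delta .\qedhere
\]
\end{proof}

\subsection{Coupling}

Put
\[
\hat d(y,y')=|t-t'|+d(\omega,\omega')^{1/2},\qquad\eta=N^{-A/4},\qquad h(r)=N^3r^\alpha .
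\]
Since $A$ is large, $h(r)\le\delta/4$ for $r\le\eta^{1/2}$.

\begin{lemma}\label{couple}
\begin{enumerate}
\item For any $y,y'$, the blocks starting from $y$ and $y'$ can be coupled so that the final states are at $\hat d$-distance at most $\eta$ with probability at least $3/4$.
\item Let $\hat d(y,y')\le r\le\eta^{1/2}$ and $|w|=N$. Then
\[
p_w(y')\ge(1-h(r))\,p_w(y),\qquad\hat d(T_wy,T_wy')\le r\,e^{S_w(y)+h(r)} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By $(b_N)$ and Kantorovich duality for the metric $d^\alpha$, the final states can be coupled with $\EE\,d^\alpha\le CN^{-A}$. Then $d>\eta^2/4$ has probability at most $CN^{-A/2}$, and $d\le\eta^2/4$ implies $\hat d\le\eta$. The final state determines the word, so this is a coupling of the blocks.

(2) The first inequality follows from Lemma \ref{dist}. For the second, change first $t$ to $t'$ and then $\omega$ to $\omega'$. Since $d(\omega,\omega')\le r^2$, Lemma \ref{dist} gives
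\[
|g_{\omega,w}(t)-g_{\omega',w}(t')|\le e^{S_w(y)+CN^2r^\alpha}|t-t'|+CNr^2 .
\]
Moreover $d(\omega w,\omega'w)^{1/2}=\beta^{N/2}d(\omega,\omega')^{1/2}$, and $\beta^{N/2}\le(2N)^{-1}\le e^{S_w(y)}$. Adding the two terms, we get
\[
\hat d(T_wy,T_wy')\le re^{S_w(y)}\big(e^{CN^2r^\alpha}+CN^2r\big)\le re^{S_w(y)+h(r)}.\qedhere
\]
\end{proof}

We couple two copies $X,X'$ of the chain by repeating the following \emph{cycle}. The sums $S$ and $\Xi$ always refer to the first copy.

First run one block with the coupling of Lemma \ref{couple}(1), chosen measurably in the pair of states. If the final $\hat d$-distance exceeds $\eta$, the cycle ends.

Otherwise put $r_0=\eta$ and run further blocks $j=0,1,\dots$. At the start of block $j$ the distance is at most $r_j\le\eta^{1/2}$. The first copy, at $y$, chooses its word $w$ with law $p_w(y)$. Independently, with probability $1-h(r_j)$, the second copy, at $y'$, uses the same word. With probability $h(r_j)$ it chooses its word with law
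\[
\big(p_w(y')-(1-h(r_j))p_w(y)\big)/h(r_j),
\]
and we say that the cycle is \emph{broken}. In both cases we put
\begin{equation}\label{rj}
r_{j+1}=r_j\,e^{S_w(y)+h(r_j)} .
\end{equation}
The cycle ends after block $j$ if it is broken or if $r_{j+1}>\eta^{1/2}$. Let $\tau\le\infty$ be the number of these further blocks, with $\tau=0$ if the first block fails. By Lemma \ref{couple}(2) the construction is consistent, and each copy has the law of the chain.

\begin{lemma}\label{green}
Whatever the states at the start of the cycle, $\EE\sum_{j<\tau}r_j^\sigma\le N^{-5}$.
\end{lemma}

\begin{proof}
Let $\tilde r_j$ be the product of $r_j$ and the value of $e^U$ at the state of $X$ at the start of block $j$. It agrees with $r_j$ up to a factor $C$, and $\tilde r_{j+1}=\tilde r_je^{\Xi+h(r_j)}$.

Suppose that $N\lambda\ge-\delta$. By Lemma \ref{fluct}, on $\{j<\tau\}$ the conditional expectation of $\tilde r_{j+1}^\sigma$ is at least $(1+\delta)\tilde r_j^\sigma$. Summing, we get for every $n$
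\[
\delta\;\EE\sum_{j<\tau\wedge n}\tilde r_j^\sigma\le\EE\,\tilde r_{\tau\wedge n}^\sigma\le(CN\eta^{1/2})^\sigma .
\]

Suppose that $N\lambda<-\delta$. By \eqref{Xi}, the variable $\Xi+h(r_j)$ has conditional mean at most $-\delta/2$ and modulus at most $N$. Let $\sigma'=\delta/(4N^2)$. Since $e^x\le1+x+x^2$ for $|x|\le1$, on $\{j<\tau\}$ the conditional expectation of $\tilde r_{j+1}^{\sigma'}$ is at most $(1-\sigma'\delta/4)\tilde r_j^{\sigma'}$. Hence $\EE\sum_{j<\tau}r_j^{\sigma'}\le C/(\sigma'\delta)$. Also $r_j^\sigma\le\eta^{\sigma/4}r_j^{\sigma'}$ for $j<\tau$.

In both cases $\EE\sum_{j<\tau}r_j^\sigma\le N^K\eta^{\sigma/4}$. This is at most $N^{-5}$ since $A$ is large.
\end{proof}

The next lemma contains the case of a zero exponent. Each cycle raises $S$ by a definite amount on average, so cycles cannot occur with positive frequency.

\begin{lemma}\label{sync}
If some ergodic stationary measure $\mu$ has $\int\psi\,d\mu\le0$, then $\mu$ is the only stationary measure.
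\end{lemma}

\begin{proof}
Let $\mu'$ be any ergodic stationary measure. Start $X$ with law $\mu$ and $X'$ with law $\mu'$, and couple them as above. By the ergodic theorem, almost surely their empirical measures converge to $\mu$ and $\mu'$, and $S_n/n\to\int\psi\,d\mu\le0$. It therefore suffices to prove that, with positive probability,
\begin{equation}\label{goal}
\liminf_{n\to\infty}\frac1n\sum_{k<n}d(X_k,X_k')^\alpha=0 .
\end{equation}

Call a cycle \emph{good} if its first block succeeds and it is never broken. Define
\[
R=\sum_{j<\tau}h(r_j)+\mathbf 1_{\rm broken}\,\log\frac{2N}{r_{\tau-1}} .
\]
Condition on the past at the start of the cycle. By Lemma \ref{green}, the probability of a break is $\EE\sum_{j<\tau}h(r_j)\le N^{-2}$. So the cycle is good with probability at least $1/2$. Since $r^\alpha\log(1/r)\le Cr^\sigma$, we also have
\[
\EE R=\EE\sum_{j<\tau}h(r_j)\Big(1+\log\frac{2N}{r_j}\Big)\le CN^4\,\EE\sum_{j<\tau}r_j^\sigma\le1 .
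\]

We need two bounds for a single cycle. At most two of its blocks use different words for the two copies. On any other block $j$, the sum of $d(X_k,X_k')^\alpha$ is at most $CN(Nr_j)^\alpha\le h(r_j)$ by Lemma \ref{dist}. Thus
\begin{equation}\label{disc}
\sum_{k\text{ in the cycle}}d(X_k,X_k')^\alpha\le4N+R .
\end{equation}

Next suppose that the cycle ends, and let $Z$ be the increase of $S$ during it. The first block contributes at least $-\log(2N)$. By \eqref{rj}, the other blocks contribute $\log(r_\tau/\eta)-\sum_{j<\tau}h(r_j)$. If the cycle is good, then $r_\tau>\eta^{1/2}$. If it is broken, then $r_\tau/\eta\ge r_{\tau-1}/(2N)$. Hence
\begin{equation}\label{gain}
Z\ge\mathbf 1_{\rm good}\,\frac A8\log N-\log(2N)-R .
\end{equation}

Let $R_i$ be the value of $R$ in the $i$-th cycle. If some cycle never ends, regard all later cycles as good, with $R_i=0$. Almost surely all the $R_i$ are finite. By the law of large numbers for bounded martingale differences, almost surely the lower density of good cycles is at least $1/2$. By Fatou's lemma, $\liminf\frac1k\sum_{i\le k}R_i$ has expectation at most $1$. So with probability at least $2/3$,
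\begin{equation}\label{sub}
\sum_{i\le k}R_i\le3k\quad\text{for infinitely many }k .
\end{equation}
We prove \eqref{goal} on this event.

If some cycle never ends, then the sum in \eqref{goal} is bounded, by \eqref{disc}. Otherwise let $L_k$ be the time at which the $k$-th cycle ends. For large $k$ satisfying \eqref{sub}, the bound \eqref{gain} gives
\[
S_{L_k}\ge k\Big(\frac A{17}\log N-\log(2N)-3\Big)\ge k .
\]
Since $\limsup S_n/n\le0$, we have $k/L_k\to0$ along these $k$. By \eqref{disc}, the sum in \eqref{goal} up to time $L_k$ is at most $(4N+3)k=o(L_k)$.
\end{proof}

\subsection{Positive exponents}

\begin{proof}[Proof of Proposition \ref{dich}]
We have seen that (I) holds if $N=\infty$. By Lemma \ref{sync}, it also holds if $N<\infty$ and some stationary measure has $\int\psi\,d\mu\le0$, since one of its ergodic components then has the same property. So assume that $N<\infty$ and that all these integrals are positive. We prove the second assertion of (II).

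By \eqref{Ubounds}, $N\lambda\ge-CN^{1-A}\ge-\delta$. By Lemma \ref{fluct}, from every state there is a word $w$ of length $N$ along which $\Xi\ge\delta$. For a fixed word, $\Xi$ is an $\alpha$-H\"older function of the initial state with constant at most $CN^4$. So there is $\ell=N^{-K}$ with the following property. For every $\omega$ and every interval $I$ of length at most $\ell$, some word $w$ gives $\Xi\ge\delta/2$ on all of $\{\omega\}\times I$.

Such a word multiplies the weighted length $\int_Ie^{U(\omega,t)}dt$ by at least $e^{\delta/2}$. As $U$ is bounded, by repeating this we map any interval onto an interval of length greater than $\ell$. We may therefore assume that $I_1$ and $I_2$ have length $\ell$.

Let $m_i$ be the midpoint of $I_i$. By Lemma \ref{couple}(1) there are words $w_i$ of length $N$ such that the states $T_{w_i}(\omega_i,m_i)=(\omega_i',m_i')$ are at $\hat d$-distance at most $\eta$. The image of $I_i$ contains the interval of radius $\ell/(4N)$ about $m_i'$. By \eqref{hol}, for any $x$ the point $H^x_{\omega_1',\omega_2'}(m_1')$ is within $C\eta$ of $m_2'$. Since $A$ is large, $C\eta<\ell/(4N)$, so this point lies in the image of $I_2$.
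\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Proposition \ref{coding}]
We use the following facts about maps $f$ in a small $C^2$ neighbourhood of $f_0$. All constants are uniform on the neighbourhood.
\begin{itemize}
\item[(i)] The invariant bundles are H\"older, $f$ is dynamically coherent, and its center leaves are $C^2$. There is a homeomorphism, tending to the identity as $f\to f_0$, which sends the center, center-stable and center-unstable leaves of $f_0$ to those of $f$ and conjugates the actions on center leaves \cite{HPS,PSW2}.
\item[(ii)] The strong unstable foliation is $C^1$ inside each center-unstable leaf \cite[Theorem B]{PSW1}. Its holonomy between center leaves, from $p$ to $p'$, has derivative
\[
\prod_{j\ge1}\|Df|E^c(f^{-j}p')\|\big/\|Df|E^c(f^{-j}p)\| .
\]
This product is H\"older, and it tends uniformly to $1$ as $f\to f_0$. The same holds for the strong stable foliation.
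\item[(iii)] Strong holonomies are H\"older. The strong stable holonomy is $\theta$-H\"older, $\theta<1$, if for some $n$ we have $\|Df^n|E^s\|\,\|Df^n|E^u\|^\theta<\|Df^n|E^c\|$ at every point; see \cite{PSW1} and \cite[Section 4]{PSW2}.
\end{itemize}
Since $f_0$ is bunched, the condition in (iii) holds for any given $\theta<1$ on a sufficiently small neighbourhood of $f_0$.

\emph{Step 1: the coding.} Take a Markov family of small size for the flow in case (F), and a Markov partition of small size for the quotient map in case (E) \cite{Bo1,Bo2,Ra}. We may assume that the subshift is mixing, after replacing the return map by a power on one cyclic class if necessary.

Each pair $(\omega,x)$ determines an orbit of $\phi^t$. By (i) it determines a center leaf of $f$, which we regard as a parametrised line. Lines with the same past are related by unstable holonomy. Lines with the same future and the same symbol $\omega_0$ are related by stable holonomy. In case (F), $f$ acts on each line by a map close to the unit translation. The holonomies are first defined on a bounded part of the line, and they extend to the whole line by commuting with $f$.

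For each symbol $a$ fix a pair $(\omega^a,x^a)$ with $\omega^a_0=a$. Choose a parametrisation $s\mapsto z(\omega^a,x^a,s)$ of its line which is $C^2$ bounded and $C^1$ close to the flow parametrisation for bounded $s$. We require it to be $1$-periodic in case (E), and to conjugate $s\mapsto s+1$ to $f$ in case (F). The latter is arranged by modifying the parametrisation near the ends of a fundamental domain. Transport it by stable holonomy to the lines $(\omega,x^a)$ with $\omega_0=a$, and then by unstable holonomy to the lines $(\omega,x)$. This defines $z$, and (b) follows from (ii).

The formulas in (c) define $\tilde g_{\omega a}$. It does not depend on $x$, because both sides are invariant under unstable holonomy. It commutes with $s\mapsto s+1$, so it induces a circle diffeomorphism $g_{\omega a}$. For $f_0$ it is a translation, and by (ii) we have $\psi\to0$ uniformly as $f\to f_0$. In case (F) the translation is cohomologous to minus the return time. This gives the inequality in (c) for $f_0$, and hence for nearby $f$ by cutting words into pieces of a fixed large length.

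If $\omega$ and $\omega'$ have a common ending of length $k$, then $z(\omega,x^a,s)$ and $z(\omega',x^a,s)$ are exponentially close in $k$ along a strong stable leaf. By (ii) and (iii), there is $\beta<1$ such that for bounded $s,s'$ and $k\ge1$,
\begin{equation}\tag{A.1}\label{close}
d_M\big(z(\omega,x,s),z(\omega',x,s')\big)\le C(\beta^k+|s-s'|).
\end{equation}
With the product formula in (ii), this gives the bounds on $g$ and $\psi$ in (H1), for some $\alpha$.

Suppose that $z(\omega',x,s')$ is the image of $z(\omega,x,s)$ under stable holonomy. By \eqref{close}, after $k$ steps along $x$ the two circle coordinates differ by $O(\beta^k)$. So $|H_w(s)-s'|\le C(\beta e^\eps)^{|w|}$ for initial words $w$ of $x$. This proves (d).

\emph{Step 2: the probabilities.} For $y=(\omega,t)$ with $t\in[0,1)$, let $W_w(y)\subset W(y)$ be the set of points with future beginning with $w$. By (c), an iterate of $f$, of order comparable to $|w|$, maps $W_w(y)$ onto $W(T_wy)$. The plaques of $f$ are images of those of $f_0$ under homeomorphisms close to the identity. So each plaque is the closure of its interior in the leaf and contains a ball of uniform radius. The sets $W_w(y)$ with $|w|$ fixed have disjoint interiors, and their diameters decay exponentially in $|w|$.

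On each strong unstable leaf consider the measure, defined up to a constant factor, whose density $\varrho$ with respect to leaf volume satisfies
\[
\frac{\varrho(p')}{\varrho(p)}=\prod_{j\ge1}\frac{|\det Df|E^u(f^{-j}p)|}{|\det Df|E^u(f^{-j}p')|}.
\]
This ratio is H\"older in $(p,p')$, and $f$ preserves the family of these measures. Normalise the measure on $W(y)$, and let $p_a(y)$ be the mass of $W_a(y)$. It is bounded below by a constant $c_0>0$.

There is $k_0$ such that every plaque contains a set $W_w(y)$, $|w|=k_0$, at a definite distance from its boundary. Apply this successively inside all sub-plaques of depth $k_0,2k_0,\dots$. It follows that the points of $W(y)$ within distance $r$ of its boundary have mass at most $Cr^c$. In particular boundaries are null, $\sum_ap_a=1$, and (a) holds.

By \eqref{close}, two nearby plaques $W(y)$ and $W(y')$ are related by a homeomorphism which moves points by $O(d(y,y'))$. Identify the unstable discs containing them by a diffeomorphism that is $O(d(y,y')^c)$ close to an isometry. The symmetric difference of the two plaques then lies within $O(d(y,y')^c)$ of their boundaries. The same is true of $W_a(y)$ and $W_a(y')$. So $p_a$ is uniformly H\"older, and (H1) holds after decreasing $\alpha$.

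The same comparison shows that $p_a$ converges uniformly, as $f\to f_0$, to the corresponding function for $f_0$. That function does not depend on $t$, because $\phi^t$ commutes with $f_0$ and preserves the measures above. We call it $q_a(\omega)$. This proves (H2). Note that $\alpha,\beta,c_0$ have been chosen independently of $\kappa$.

\emph{Step 3: non-integrability.} For $f_0$ we have $H^x_{\omega,\omega'}(t)=t+\Delta_{\omega,\omega'}(x)$. Up to sign, $\Delta_{\omega,\omega'}(x)-\Delta_{\omega,\omega'}(x')$ is the displacement of the quadrilateral lying over $(\omega,x)$, $(\omega,x')$, $(\omega',x')$, $(\omega',x)$.

There is an open quadrilateral lying over the interior of one Markov rectangle, with its unstable legs in balls interior to the plaques. This is clear if $f_0$ is nowhere integrable. If $\dim M=3$, the rectangles may be taken to be bounded by two stable and two unstable arcs. These arcs cut a small open quadrilateral into finitely many quadrilaterals, each lying over one rectangle. Displacements add up, so one of them is open, and it stays open when it is shrunk slightly.

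Thus for some $\omega,\omega'$ the continuous function $\Delta_{\omega,\omega'}$ is not constant on a ball interior to the plaque. In that ball choose a smoothly embedded cylinder $[0,1]\times D$, where $D$ is a disc of dimension $\dim E^u-1$, such that
\[
\Delta_{\omega,\omega'}<a_1\ \text{ on }\{0\}\times D,\qquad\Delta_{\omega,\omega'}>a_2\ \text{ on }\{1\}\times D,
\]
for some $a_1<a_2$. Let $J=[a_1,a_2]$. By continuity there are cylinders $B\ni\omega$ and $B'\ni\omega'$ on which this persists. That is, for all $f$ close to $f_0$, all pasts in $B$ and $B'$, and all $t$, the plaque contains such a cylinder, of uniform geometry, on whose ends $H^x_{\omega,\omega'}(t)-t$ satisfies the same inequalities.

By (d), $H^x_{\omega,\omega'}(t)$ is obtained from the point $z(\omega,x,t)$ in two steps. We first apply the strong stable holonomy to the center-unstable plaque of $\omega'$. We then project along strong unstable leaves to a center leaf. The second map is Lipschitz by (ii). The first is $\theta$-H\"older with $\theta=1/(1+\kappa)$ by (iii), if $f$ is close enough to $f_0$.

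Let $t'\in t+J$. By the intermediate value theorem, each segment $[0,1]\times\{\cdot\}$ of the cylinder contains a point where $H^x_{\omega,\omega'}(t)=t'$. So it contains an interval of length $c\,\eta^{1/\theta}$ on which $|H^x_{\omega,\omega'}(t)-t'|\le\eta$. By Fubini's theorem and (a), the set of such $x$ has probability at least $c\,\eta^{1+\kappa}$. This is (H3).
\end{proof}

\begin{thebibliography}{BDPP}

\bibitem[ABV]{ABV} J. F. Alves, C. Bonatti, M. Viana, \emph{SRB measures for partially hyperbolic systems whose central direction is mostly expanding}, Invent. Math. 140 (2000), 351--398.

\bibitem[AV1]{AV1} M. Andersson, C. H. V\'asquez, \emph{On mostly expanding diffeomorphisms}, Ergodic Theory Dynam. Systems 38 (2018), 2838--2859.

\bibitem[AV2]{AV2} M. Andersson, C. H. V\'asquez, \emph{Statistical stability of mostly expanding diffeomorphisms}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 37 (2020), 1245--1270.

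\bibitem[BS]{BS} P. Baxendale, D. Stroock, \emph{Large deviations and stochastic flows of diffeomorphisms}, Probab. Theory Related Fields 80 (1988), 169--215.

\bibitem[BDV]{BDV} C. Bonatti, L. J. D\'iaz, M. Viana, \emph{Dynamics beyond uniform hyperbolicity}, Springer, 2005.

\bibitem[BV]{BV} C. Bonatti, M. Viana, \emph{SRB measures for partially hyperbolic systems whose central direction is mostly contracting}, Israel J. Math. 115 (2000), 157--193.

\bibitem[Bor]{Bor} R. Bortolotti, \emph{Physical measures for certain partially hyperbolic attractors on 3-manifolds}, Ergodic Theory Dynam. Systems 39 (2019), 74--104.

\bibitem[Bo1]{Bo1} R. Bowen, \emph{Markov partitions for Axiom A diffeomorphisms}, Amer. J. Math. 92 (1970), 725--747.

\bibitem[Bo2]{Bo2} R. Bowen, \emph{Symbolic dynamics for hyperbolic flows}, Amer. J. Math. 95 (1973), 429--460.

\bibitem[Br]{Br} L. Breiman, \emph{The strong law of large numbers for a class of Markov chains}, Ann. Math. Statist. 31 (1960), 801--803.

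\bibitem[BDPP]{BDPP} K. Burns, D. Dolgopyat, Ya. Pesin, M. Pollicott, \emph{Stable ergodicity for partially hyperbolic attractors with negative central exponents}, J. Mod. Dyn. 2 (2008), 63--81.

\bibitem[CYZ]{CYZ} S. Crovisier, D. Yang, J. Zhang, \emph{Empirical measures of partially hyperbolic attractors}, Comm. Math. Phys. 375 (2020), 725--764.

\bibitem[Do1]{Do1} D. Dolgopyat, \emph{On dynamics of mostly contracting diffeomorphisms}, Comm. Math. Phys. 213 (2000), 181--201.

\bibitem[Do2]{Do2} D. Dolgopyat, \emph{On differentiability of SRB states for partially hyperbolic systems}, Invent. Math. 155 (2004), 389--449.

\bibitem[DK]{DK} D. Dolgopyat, R. Krikorian, \emph{On simultaneous linearization of diffeomorphisms of the sphere}, Duke Math. J. 136 (2007), 475--505.

\bibitem[GPS]{GPS} M. Grayson, C. Pugh, M. Shub, \emph{Stably ergodic diffeomorphisms}, Ann. of Math. 140 (1994), 295--329.

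\bibitem[HPS]{HPS} M. Hirsch, C. Pugh, M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[KB]{KB} A. Katok, with K. Burns, \emph{Infinitesimal Lyapunov functions, invariant cone families and stochastic properties of smooth dynamical systems}, Ergodic Theory Dynam. Systems 14 (1994), 757--785.

\bibitem[LY]{LY} F. Ledrappier, L.-S. Young, \emph{The metric entropy of diffeomorphisms I}, Ann. of Math. 122 (1985), 509--539.

\bibitem[LVY]{LVY} G. Liao, M. Viana, J. Yang, \emph{The entropy conjecture for diffeomorphisms away from tangencies}, J. Eur. Math. Soc. 15 (2013), 2043--2060.

\bibitem[Pl]{Pl} J. F. Plante, \emph{Anosov flows}, Amer. J. Math. 94 (1972), 729--754.

\bibitem[PSW1]{PSW1} C. Pugh, M. Shub, A. Wilkinson, \emph{H\"older foliations}, Duke Math. J. 86 (1997), 517--546; correction, 105 (2000), 105--106.

\bibitem[PSW2]{PSW2} C. Pugh, M. Shub, A. Wilkinson, \emph{H\"older foliations, revisited}, J. Mod. Dyn. 6 (2012), 79--120.

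\bibitem[Ra]{Ra} M. Ratner, \emph{Markov partitions for Anosov flows on $n$-dimensional manifolds}, Israel J. Math. 15 (1973), 92--114.

\bibitem[RW]{RW} M. R\"ockner, F.-Y. Wang, \emph{Weak Poincar\'e inequalities and $L^2$-convergence rates of Markov semigroups}, J. Funct. Anal. 185 (2001), 564--603.

\bibitem[TZ]{TZ} M. Tsujii, Z. Zhang, \emph{Perturbation of the time-1 map of a generic volume-preserving 3-dimensional Anosov flow}, arXiv:2604.18891.

\bibitem[VY]{VY} M. Viana, J. Yang, \emph{Physical measures and absolute continuity for one-dimensional center direction}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013), 845--877.

\bibitem[Wi]{Wi} A. Wilkinson, \emph{Stable ergodicity of the time-one map of a geodesic flow}, Ergodic Theory Dynam. Systems 18 (1998), 1545--1587.

\bibitem[Zh]{Zh} Z. Zhang, \emph{On the smooth dependence of SRB measures for partially hyperbolic systems}, arXiv:1701.05253.

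\end{thebibliography}
\end{document}
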